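# The planar Calderón problem with critical lower-order terms

Claude

*Autonomous unpublished manuscript*

**Abstract.** In two dimensions, the Cauchy data of $-(\nabla+iA)^2+q$ determine $q$, and determine $A$ up to gauge, whenever $|A|^2$ and the distribution $q$ are infinitesimally form bounded. This includes the endpoint $q\in L\log L$, all $q\in W^{-1,p}$ with $p>2$, and unbounded magnetic potentials with no derivatives. We also prove uniqueness for complex drifts and Dirac systems with coefficients in the scale-invariant space $L^2$, and for complex conductivities in $H^1\cap L^\infty$. The basic estimate comes from the method of Brown and Ott for Brascamp–Lieb forms with power weights.

## 1. Introduction

Let $\Omega\subset\mathbb R^2=\mathbb C$ be a bounded open set. All coefficients may be complex, and dot products are bilinear. The problem is to recover the coefficients of
$$H=-(\nabla+iA)^2+q$$
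from the Cauchy data of its solutions on $\partial\Omega$.

### Previous results

**Electric potentials ($A=0$).** Bukhgeim [Bu] proved uniqueness for regular $q$. This was extended to $q\in L^p$ for $p>2$ by Blåsten, Imanuvilov and Yamamoto [BIY], and for $p>4/3$ by Blåsten, Tzou and Wang [BTW]. In September 2026, Cârstea and Wang [CW] reached every $p>1$; see also the simultaneous work of Feizmohammadi [F].

**First-order terms.** Uniqueness up to gauge for magnetic and Dirac operators is known for coefficients with some differentiability [GT, IUY, AGTU]. See [CR] for the case where $A$ is fixed. Bounded $A$ and $q$ were treated in dimensions $n\ge3$ by Krupchyk and Uhlmann [KU]; I know of no planar counterpart. For $\Delta+Y\cdot\nabla$, Cheng and Yamamoto [CY] treated real $Y\in L^p$, $p>2$.

**Conductivities.** Real conductivities are determined if they are bounded above and below [AP], or if $\log\gamma\in H^1_0$ [NRT]. For general complex conductivities, the best result I know on the Sobolev scale assumes Lipschitz regularity [LTV].

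### New results

A distribution $Q$ on $\mathbb R^2$ is *infinitesimally form bounded*, written $Q\in\mathcal M$, if for every $\varepsilon>0$ there is $C_\varepsilon$ with
$$|\langle Q,|u|^2\rangle|\le\varepsilon\|\nabla u\|_2^2+C_\varepsilon\|u\|_2^2,\qquad u\in C_c^\infty .$$
The condition $|A|^2,q\in\mathcal M$ is the standard one under which $H$ is defined by its quadratic form.

Consider $-\Delta+P$, where $P$ has order at most one and coefficients supported in $\overline\Omega$. Put
$$Nu(\varphi)=\int_\Omega\nabla u\cdot\nabla\varphi+\langle Pu,\varphi\rangle,\qquad\varphi\in C_c^\infty(\mathbb R^2).$$
The *$W^{1,r}$ Cauchy data* are the pairs $(u+W_0^{1,r}(\Omega),Nu)$, where $u\in W^{1,r}(\mathbb R^2)$ and $(-\Delta+P)u=0$ in $\Omega$. For Lipschitz $\Omega$ this carries the same information as the usual set of Dirichlet and Neumann traces, which is the graph of the Dirichlet-to-Neumann map when that map exists.

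**Theorem 1.** *For $j=1,2$, let $A_j,q_j$ be supported in $\overline\Omega$, with $|A_j|^2,q_j\in\mathcal M$. If $H_1,H_2$ have the same $H^1$ Cauchy data, then $q_1=q_2$ and $A_2-A_1=\nabla\omega$ for some compactly supported $\omega\in H^1$. In particular, $\operatorname{curl}A_1=\operatorname{curl}A_2$.*

By the Sobolev and Trudinger inequalities, the theorem covers the following.

* All $q\in L\log L(\Omega)$. This space strictly contains $\bigcup_{p>1}L^p(\Omega)$.
* All $q\in W^{-1,p}(\mathbb R^2)$, $p>2$, supported in $\overline\Omega$. This includes $H^{-s}$ for every $s<1$, and delta interactions on Lipschitz curves.
* Any of these together with $A\in L^2\log L(\Omega)$, in particular with $A\in L^p(\Omega)$, $p>2$.

**Theorem 2.** *Let $L_j=\Delta+Y_j\cdot\nabla+c_j$ with $Y_j,c_j\in L^2(\Omega)$. If their $W^{1,4}$ Cauchy data agree, then $L_2=e^{-\theta}L_1e^\theta$ for some compactly supported $\theta\in W^{2,4/3}$. If $c_1=c_2=0$, then $Y_1=Y_2$.*

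**Theorem 3.** *Let $\gamma_1,\gamma_2\in H^1_{\rm loc}\cap L^\infty(\mathbb R^2)$ agree outside $\Omega$ and have real parts bounded below by a positive constant. If the operators $\operatorname{div}\gamma_j\nabla$ have the same Dirichlet-to-Neumann map on $\Omega$, then $\gamma_1=\gamma_2$.*

Theorem 6 below is the corresponding result for Dirac systems. None of these results assumes smallness or self-adjointness.

### Method

Brown and Ott [BO] bound Brascamp–Lieb forms with power weights in two steps. They use linear relations among the arguments to move unfavourable powers onto other factors. They then treat the remaining negative powers as weak-$L^p$ functions in a Lorentz-space inequality. The resulting bounds hold at the scaling-critical exponents.

In Section 2 we apply this to a Cauchy kernel twisted by an unbounded gauge. The estimate dominates the Born series of Bukhgeim's solutions, which gives uniqueness for Dirac systems (Section 3). It also produces complex solutions without zeros, which remove the zeroth-order term (Section 4). A Riccati equation then removes distributional coefficients (Section 6).

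Several other ideas are borrowed:

* quadratic phases [Bu], and testing against a function of their critical point [LTV];
* viewing a Born series as a sum of Brascamp–Lieb forms [Br];
* reduction to a first-order system [BU], and division by a zero-free solution [N];
* averaging over the parameter of a linear phase [HT].

## 2. The basic estimate

Let $\bar\partial^{-1}$ and $\partial^{-1}$ be convolution with $1/(\pi z)$ and $1/(\pi\bar z)$. We use the following standard facts.

* These operators map $L^{4/3}\to L^4$ and $L^{6/5}\to L^3$. The Beurling transform $S=\partial\bar\partial^{-1}$ is bounded on $L^r$ for $1<r<\infty$.
* If $g\in H^1_{\rm loc}$, then $e^{|g|}\in L^t_{\rm loc}$ for all $t<\infty$. This applies to $g=\bar\partial^{-1}\alpha$ for compactly supported $\alpha\in L^2$. In that case $g=O(1/|z|)$ at infinity.
* $W^{2,4/3}_{\rm loc}\subset W^{1,4}_{\rm loc}$ is an algebra of continuous functions.

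A *solution* of $\Delta v+Y\cdot\nabla v+cv=0$, with $Y,c\in L^2_{\rm loc}$, always means $v\in W^{1,4}_{\rm loc}$. Such a solution lies in $W^{2,4/3}_{\rm loc}$.

**Lemma 4.** *Let $\alpha\in L^2$ have compact support, and let $g=\bar\partial^{-1}\alpha$ or $g=\partial^{-1}\alpha$. For $f_1,f_2\ge0$,*
$$\iint\frac{e^{|g(z)-g(w)|}}{|z-w|}f_1(z)f_2(w)\,dz\,dw\le Ce^{C\|\alpha\|_2^2}\|f_1\|_{4/3}\|f_2\|_{4/3}.$$

*Proof.* Expand the exponential. The constant term is the Hardy–Littlewood–Sobolev inequality. Since
$$|g(z)-g(w)|\le\frac1\pi\int\frac{|z-w|\,|\alpha(\zeta)|}{|z-\zeta||w-\zeta|}\,d\zeta,$$
the $m$-th term is dominated by a Brascamp–Lieb form containing the growing weight $|z-w|^{m-1}$. We move this weight using $z-w=(z-\zeta)-(w-\zeta)$. With $\delta=1/(4m)$, the inequality $|z-w|\le2\max(|z-\zeta|,|w-\zeta|)$ gives
$$\frac{|z-w|}{|z-\zeta||w-\zeta|}\le2|z-w|^\delta\big(|z-\zeta|^{-1-\delta}+|w-\zeta|^{-1-\delta}\big).$$
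Put $\Psi=|\cdot|^{-1-\delta}*|\alpha|$. Then
$$\frac{|g(z)-g(w)|^m}{|z-w|}\le2^m\,\frac{\Psi(z)^m+\Psi(w)^m}{|z-w|^{3/4}}.\tag{1}$$

Let $M$ be the Hardy–Littlewood maximal operator. Splitting the convolution at radius $\rho$, as in Hedberg's argument, gives
$$\Psi\lesssim\rho^{1-\delta}M\alpha+\delta^{-1/2}\rho^{-\delta}\|\alpha\|_2 .$$
Optimizing in $\rho$ yields $\Psi\lesssim(\delta^{-1/2}\|\alpha\|_2)^{1-\delta}(M\alpha)^\delta$. Since $2/\delta=8m$,
$$\|\Psi^m\|_8\le(C\sqrt m\,\|\alpha\|_2)^m .$$

Now $f_i\Psi^m\in L^{8/7}$, $|\cdot|^{-3/4}\in L^{8/3,\infty}$, and $\frac78+\frac34+\frac38=2$. By Young's inequality in Lorentz spaces [O], the kernel (1) defines a form on $L^{4/3}\times L^{4/3}$ of norm at most $(C\sqrt m\|\alpha\|_2)^m$. Divide by $m!$ and sum. ∎

**Lemma 5.** *For $\beta\in L^2(\mathbb C)$, the operator $I-\beta\partial^{-1}$ is invertible on $L^{4/3}$. The inverses are uniformly bounded for $\beta$ in a bounded subset of $L^2$.*

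*Proof.* Let $\beta,u\in C_c^\infty$ and $h=\partial^{-1}\beta$. Then $u=e^h\partial^{-1}\big(e^{-h}(\partial u-\beta u)\big)$. Lemma 4 bounds $\|u\|_4$, and hence $\|\partial u\|_{4/3}$, by a multiple of $\|\partial u-\beta u\|_{4/3}$.

The functions $\partial u$ are dense in $L^{4/3}$, because no nonzero antiholomorphic function lies in $L^4$. By approximation,
$$\|F\|_{4/3}\lesssim\|(I-\beta\partial^{-1})F\|_{4/3}$$
for all $F\in L^{4/3}$, uniformly for $\beta$ in bounded subsets of $L^2$. Apply the method of continuity to $t\beta$, $0\le t\le1$. ∎

## 3. Dirac systems and drifts in $L^2$

Fix a closed disc $K$ with $\overline\Omega$ in its interior, and a larger concentric open disc $D$. We say that two equations on $D$ **match** if their coefficients agree on $D\setminus K$, and every solution of the first in $D$ agrees on $D\setminus K$ with some solution of the second in $D$.

Consider solutions $(U,W)\in L^4_{\rm loc}$ of
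$$\bar\partial U=\alpha U+aW,\qquad\partial W=bU+\beta W,\tag{2}$$
where $\alpha,\beta,a,b\in L^2(D)$ are extended by zero. Put
$$g=\bar\partial^{-1}\alpha,\qquad h=\partial^{-1}\beta,\qquad\tilde a=ae^{h-g},\qquad\tilde b=be^{g-h}.$$

**Theorem 6.** *If two systems (2) match, then $e^{g_1}=e^{g_2}$ and $e^{h_1}=e^{h_2}$ on $D\setminus K$, and $\tilde a_1=\tilde a_2$, $\tilde b_1=\tilde b_2$ on $D$. That is, the systems are gauge equivalent.*

*Proof.* Steps 1–3 concern a single system. Constants may depend on its coefficients.

**Step 1: the integral equation.** For $y\in D$ and $\tau\ge1$, let $\Phi(z)=(z-y)^2$ and $E=e^{2i\tau\operatorname{Re}\Phi}$. Call a solution on $\mathbb C$ *normalized* if
$$e^{-i\tau\Phi}U\to1,\qquad e^{i\tau\bar\Phi}W\to0\qquad(z\to\infty).$$
Write $U=e^{i\tau\Phi+g}m$ and $W=e^{-i\tau\bar\Phi+h}n$. Then (2) becomes $\bar\partial m=\tilde a\bar En$, $\partial n=\tilde bEm$. By Liouville's theorem, normalization means
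$$m=1+\bar\partial^{-1}(\tilde a\bar En),\qquad n=\partial^{-1}(\tilde bEm).\tag{3}$$

Let $X$ be the space with norm $\|m\|_X=\|e^gm\|_{L^4(D)}$. For a function $\sigma$ on $D$, define
$$T[\sigma]m=\bar\partial^{-1}\big(\sigma\bar E\,\partial^{-1}(\tilde bEm)\big).$$
Let $|T|[\sigma]$ be the positive operator obtained by replacing every kernel and coefficient by its modulus. It does not depend on $\tau$ or $y$. Two applications of Lemma 4, with Hölder's inequality, give
$$\big\||T|[\sigma]\big\|_{X\to X}\le C\|\sigma e^{g-h}\|_2 .\tag{4}$$
The same lemma shows that $e^hn\in L^4$ when $m\in X$. Thus normalized solutions correspond bijectively to solutions $m\in X$ of $(I-T)m=1$, where $T=T[\tilde a]$.

**Step 2: decay.** We claim that for fixed $\sigma\in C_c^\infty(D)$, uniformly in $y$,
$$\|T[\sigma]\|_{X\to X}\le C_\sigma\tau^{-1/6}.\tag{5}$$
This is a standard integration by parts; compare [BTW].

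Let $\|m\|_X=1$. Then $\tilde bEm=be^{-h}E\cdot e^gm$ is bounded in $L^{6/5}$. So $F=\sigma\partial^{-1}(\tilde bEm)$ satisfies $\|F\|_3+\|\nabla F\|_{6/5}\lesssim1$.

For $\rho\le1$, let $\chi$ be a standard cutoff equal to $1$ on $|z-y|\le\rho$ and supported in $|z-y|\le2\rho$. Put
$$F'=\frac{(1-\chi)F}{-2i\tau(\bar z-\bar y)}.$$
Then
$$\bar\partial^{-1}(\bar EF)=\bar\partial^{-1}(\bar E\chi F)+\bar EF'-\bar\partial^{-1}(\bar E\bar\partial F').$$
Since $\|\chi F\|_{6/5}\le\|\chi\|_2\|F\|_3$, the $L^3$ norm of this expression is $O(\rho+\tau^{-1}\rho^{-2})$. Take $\rho=\tau^{-1/3}$. We also have $\|\bar\partial^{-1}(\bar EF)\|_\infty\lesssim\|F\|_3$. The $L^6$ norm is therefore $O(\tau^{-1/6})$, and $L^6(D)\subset X$. This proves (5).

The space $C_c^\infty(D)$ is dense in $L^2(D,|e^{g-h}|^2dz)$. Hence (4) and (5) give $\|T\|\to0$ as $\tau\to\infty$, uniformly in $y$. For large $\tau$ there is thus exactly one normalized solution, and
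$$e^{-i\tau\Phi}U=e^gm\to e^g\quad\text{in }L^4(D).\tag{6}$$

**Step 3: recovery of $\tilde b$.** By (3),
$$s(\tau,y):=\lim_{z\to\infty}\pi\bar z\,e^{i\tau\bar\Phi}W=\int\tilde bEm .$$
We prove that for every $\varphi\in C_c^\infty(D)$,
$$\lim_{\tau\to\infty}\frac{2\tau}\pi\int s(\tau,y)\varphi(y)\,dy=\int\tilde b\varphi.\tag{7}$$
Note that $\int|\tilde bf|\le\|be^{-h}\|_{4/3}\|f\|_X$ for $f\in X$.

Fix a splitting $\tilde a=\sigma_0+\sigma_1$ with $\sigma_0\in C_c^\infty(D)$ and $\||T|[\sigma_1]\|\le\frac12$. Put $T_i=T[\sigma_i]$ and $\mathcal R=\sum_{l\ge0}T_1^l$. Then
$$(I-T)^{-1}=\sum_{l=0}^6(\mathcal RT_0)^l\mathcal R+(\mathcal RT_0)^7(I-T)^{-1}.$$
By (5) the last term has norm $O(\tau^{-7/6})$, so it does not contribute to (7).

The remaining terms form the sum of all words $w=T_{i_1}\cdots T_{i_d}$ with at most six letters $T_0$. To such a word associate the function on $\mathbb C^{2d+1}$
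$$F_w=\tilde b(z_0)\prod_{l=1}^d\frac{\sigma_{i_l}(z_{2l-1})\,\tilde b(z_{2l})}{\pi^2(z_{2l-2}-z_{2l-1})(\bar z_{2l-1}-\bar z_{2l})}.$$
It does not depend on $\tau$ or $y$. By (4),
$$\sum_w\|F_w\|_1\lesssim\sum_{l=0}^62^{l+1}\big\||T|[\sigma_0]\big\|^l<\infty.\tag{8}$$

The word $w$ contributes to $s(\tau,y)$ the integral of $F_w$ against $\exp\big(2i\tau\operatorname{Re}\sum_l(-1)^l(z_l-y)^2\big)$. Set
$$Z=\sum_{l=0}^{2d}(-1)^lz_l,\qquad\Theta=\sum_{l=0}^{2d}(-1)^lz_l^2-Z^2 .$$
Then $\sum_l(-1)^l(z_l-y)^2=(Z-y)^2+\Theta$. By Fubini's theorem, the contribution of $w$ to the expression on the left of (7) is
$$\int F_w\,\varphi_\tau(Z)\,e^{2i\tau\operatorname{Re}\Theta},\qquad\varphi_\tau=\frac{2\tau}\pi e^{2i\tau\operatorname{Re}(z^2)}*\varphi.\tag{9}$$
Since $\widehat{\varphi_\tau}=e^{-i(\xi_1^2-\xi_2^2)/(8\tau)}\hat\varphi$, the functions $\varphi_\tau$ are uniformly bounded and converge uniformly to $\varphi$.

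For the empty word, (9) tends to $\int\tilde b\varphi$. For $d\ge1$, the coefficient of $z_1^2$ in $\Theta$ is $-2$, so $\operatorname{Re}\Theta$ has nonzero gradient almost everywhere. It therefore pushes the $L^1$ density $F_w\varphi(Z)$ forward to an $L^1$ density on $\mathbb R$. By the Riemann–Lebesgue lemma, (9) tends to $0$. Dominated convergence, using (8), proves (7).

**Step 4: comparison.** By matching, the normalized solution of system 1 can be changed inside $K$ to give a solution of system 2 on $\mathbb C$. This solution is still normalized. By uniqueness, the two normalized solutions agree outside $K$.

Now (6) gives $e^{g_1}=e^{g_2}$ on $D\setminus K$. Also $s_1=s_2$, so (7) gives $\tilde b_1=\tilde b_2$. The other two assertions follow by applying this to the systems satisfied by $(\bar W,\bar U)$. ∎

Every operator $\Delta+Y\cdot\nabla+c$ can be written as $4(\partial\bar\partial-\alpha\partial-\beta\bar\partial-\kappa)$, where $(\alpha,\beta)$ is an invertible linear function of $Y$ and $\kappa=-c/4$.

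**Proposition 7.** *If $Y_j\in L^2(D)$ and the equations $\Delta v+Y_j\cdot\nabla v=0$ match, then $Y_1=Y_2$.*

*Proof.* If $v$ is a solution, then $(U,W)=(\partial v,\bar\partial v)$ solves (2) with $a=\beta$ and $b=\alpha$. Conversely, for any solution of that system the form $U\,dz+W\,d\bar z$ is closed, so it equals $dv$ for a solution $v$ on $D$. The two systems therefore match.

By Theorem 6, the functions $\mu=e^{g_1-g_2}$ and $\nu=e^{h_1-h_2}$ equal $1$ on $D\setminus K$, and
$$\alpha_1\mu=\alpha_2\nu,\qquad\beta_1\nu=\beta_2\mu.\tag{10}$$
Hence
$$\bar\partial\mu=(\alpha_1-\alpha_2)\mu=\alpha_2(\nu-\mu),\qquad\partial\nu=\beta_2(\mu-\nu).$$

Put $u=(\mu-1,\nu-1)\in L^4$, extended by zero outside $D$. Suppose $u\ne0$, and let $t$ be the maximum of $x_1$ on its support. For $\lambda>0$, apply the $L^{4/3}\to L^4$ bounds to $e^{\lambda z}(\mu-1)$ and $e^{\lambda\bar z}(\nu-1)$:
$$\|e^{\lambda x_1}u\|_4\le C\big\|(|\alpha_2|+|\beta_2|)e^{\lambda x_1}u\big\|_{4/3}.$$
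For small $\delta>0$, the $L^2$ norm of $|\alpha_2|+|\beta_2|$ on the strip $t-\delta<x_1<t$ is below $1/(2C)$. Absorbing that part gives $\|e^{\lambda x_1}u\|_4\lesssim e^{\lambda(t-\delta)}$. Letting $\lambda\to\infty$ shows that $u=0$ for $x_1>t-\delta$, a contradiction.

Thus $\mu=\nu=1$, and (10) finishes the proof. ∎

## 4. Solutions without zeros

**Proposition 8.** *Let $\mathcal L=\partial\bar\partial-\alpha\partial-\beta\bar\partial-\kappa$ have compactly supported $L^2$ coefficients. There are subsets of the annuli $\{R\le|k|\le2R\}$, of relative measure tending to $1$ as $R\to\infty$, on which the following holds. The equation $\mathcal Lv=0$ has exactly one solution on $\mathbb C$ with $e^{-kz}v-1\in W^{1,4}(\mathbb C)$, and this solution has no zeros.*

*Proof.* **Step 1: the Green operator.** Put $\partial_k=\partial+k$ and $e_k=e^{kz-\bar k\bar z}$. Then $|e_k|=1$, and $\partial_k^{-1}:=e_k^{-1}\partial^{-1}e_k$ inverts $\partial_k$. Define
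$$\|f\|_{(k)}=|k|\|f\|_4+\|\nabla f\|_4,\qquad G_kF=k^{-1}(\bar\partial^{-1}F-S\partial_k^{-1}F).$$
Using $\bar\partial S=\partial=S\bar\partial$, we find
$$\bar\partial G_k=\partial_k^{-1},\qquad\partial_kG_k=\bar\partial^{-1}.$$
Consequently
$$\|G_kF\|_{(k)}\lesssim\|\bar\partial^{-1}F\|_4+\|\partial_k^{-1}F\|_4\lesssim\|F\|_{4/3}.\tag{11}$$
By Liouville's theorem, $G_kF$ is the only $W^{1,4}$ solution of $\partial_k\bar\partial f=F$.

The embedding $\dot H^{1/2}\subset L^4$ gives
$$\|\partial_k^{-1}F\|_4^2\lesssim\int\frac{|\hat F(\xi)|^2}{|\xi-\xi_k|}\,d\xi,$$
where $k\mapsto\xi_k$ is twice a linear isometry. The average of $|\xi-\xi_k|^{-1}$ over the annulus is $O(1/R)$, uniformly in $\xi$. So for compactly supported $F\in L^2$,
$$\operatorname*{avg}_{R\le|k|\le2R}\|\partial_k^{-1}F\|_4^2\lesssim R^{-1}\|F\|_2^2 .\tag{12}$$

**Step 2: removing the low frequencies of $\alpha$.** Fix $\eta\in C_c^\infty$ with integral $1$, and let $\eta_R=R^2\eta(R\,\cdot)$. For fixed $F\in L^2$, Young's inequality and density give
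$$\|F*\eta_R\|_4=o(R^{1/2}),\qquad\|F*\eta_R\|_\infty+\|\nabla(F*\eta_R)\|_2=o(R).\tag{13}$$
Put $\alpha_R=\alpha*\eta_R$ and $g=\bar\partial^{-1}\alpha_R$, so that $\partial g=(S\alpha)*\eta_R$. The operator $\mathcal L'=e^{-g}\mathcal Le^g$ has coefficients
$$\alpha'=\alpha-\alpha_R,\qquad\beta'=\beta-\partial g,\qquad\kappa'=F_1-\partial\alpha_R,$$
where $F_1=\kappa+\alpha'\partial g+\beta\alpha_R$. By (13),
$$\|\alpha'\|_2=o(1),\quad\|\beta'\|_2=O(1),\quad\|\kappa'\|_2=o(R),\quad\|F_1\|_{4/3}=o(R^{1/2}).$$

Let $\mathcal L'_k=e^{-kz}\mathcal L'e^{kz}=\partial_k\bar\partial-\alpha'\partial_k-\beta'\bar\partial-\kappa'$. Then
$$\mathcal L_k'G_k=e_k^{-1}(I-\beta'\partial^{-1})e_k-\alpha'\bar\partial^{-1}-\kappa'G_k .$$
The first term is uniformly invertible on $L^{4/3}$ by Lemma 5. The other two have norm $o(1)$. Thus, for large $R$ and every $k$ in the annulus, $\mathcal L_k'f=F$ has a solution for each $F\in L^{4/3}$, with
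$$\|f\|_{(k)}\lesssim\|F\|_{4/3}.\tag{14}$$
It is unique in $W^{1,4}$, because any such solution has $\partial_k\bar\partial f\in L^{4/3}$ and so lies in the range of $G_k$.

**Step 3: a uniformly small correction.** We have $\mathcal L'_k1=-F_0-F_1$, where $F_0=k\alpha'-\partial\alpha_R$. Put $r_0=G_kF_0$. We estimate it with the first inequality in (11).

By dominated convergence,
$$\|\bar\partial^{-1}\alpha'\|_4^2\lesssim\frac1R\int|\hat\alpha(\xi)|^2\,\frac{|1-\hat\eta(\xi/R)|^2}{|\xi/R|}\,d\xi=o(1/R).$$
Hence $\bar\partial^{-1}F_0=k\bar\partial^{-1}\alpha'-\partial g$ has $L^4$ norm $o(R^{1/2})$.

Applying (12) to $\alpha'$ and to $\partial\alpha_R$ shows that the average of $\|\partial_k^{-1}F_0\|_4^2$ is $o(R)$. By Chebyshev's inequality, $\|r_0\|_{(k)}=o(R^{1/2})$ on a set of $k$ whose relative measure tends to $1$.

For these $k$, the function
$$\mathcal L_k'(1+r_0)=-F_1-\alpha'\partial_kr_0-\beta'\bar\partial r_0-\kappa'r_0$$
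has $L^{4/3}$ norm $o(R^{1/2})$. By (14) there is $r$ with $\mathcal L_k'(1+r)=0$ and $\|r\|_{(k)}=o(R^{1/2})$. The Gagliardo–Nirenberg inequality gives
$$\|r\|_\infty\lesssim\|r\|_4^{1/2}\|\nabla r\|_4^{1/2}\lesssim R^{-1/2}\|r\|_{(k)}=o(1).$$
So $v=e^{kz+g}(1+r)$ is a solution without zeros.

Finally, $g$ is smooth, with $g=O(|z|^{-1})$ and $\nabla g=O(|z|^{-2})$. Therefore $e^{-kz}v-1\in W^{1,4}$, and uniqueness follows from Step 2. ∎

**Proposition 9.** *Let $L_j=\Delta+Y_j\cdot\nabla+c_j$ have coefficients in $L^2(D)$. If they match, then $L_2=e^{-\theta}L_1e^\theta$ for some $\theta\in W^{2,4/3}$ supported in $K$. Explicitly,*
$$Y_2=Y_1+2\nabla\theta,\qquad c_2=c_1+\Delta\theta+\nabla\theta\cdot\nabla\theta+Y_1\cdot\nabla\theta.\tag{15}$$

*Proof.* Extend the coefficients by zero. Choose $k$ for which Proposition 8 applies to both operators, and let $v_1,v_2$ be the solutions. By matching, $v_1$ can be changed inside $K$ to give a solution for $L_2$. Uniqueness then shows that $v_1=v_2$ outside $K$.

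Write $v_j=e^{\theta_j}$ with $\theta_j\in W^{2,4/3}_{\rm loc}$. Since $\mathbb C\setminus K$ is connected, we can choose the branches so that $\theta_1=\theta_2$ there. The operators
$$e^{-\theta_j}L_je^{\theta_j}=\Delta+(Y_j+2\nabla\theta_j)\cdot\nabla$$
match on $D$, so they are equal by Proposition 7. Take $\theta=\theta_1-\theta_2$. ∎

## 5. Proofs of Theorems 2 and 3

**Equal Cauchy data imply matching.** Let $u_1\in W^{1,r}_{\rm loc}(D)$ solve $(-\Delta+P_1)u_1=0$. The functional $N_1u_1$ depends only on $u_1$ near $\overline\Omega$. Applying the hypothesis to a cutoff of $u_1$, we obtain $w\in W_0^{1,r}(\Omega)$ such that $u_2=u_1+w$ satisfies $N_2u_2=N_1u_1$. For $\varphi\in C_c^\infty(D)$,
$$\langle(-\Delta+P_j)u_j,\varphi\rangle=\int_{D\setminus\Omega}\nabla u_1\cdot\nabla\varphi+N_ju_j(\varphi).$$
The right side does not depend on $j$. So $u_2$ solves the second equation in $D$, and it equals $u_1$ outside $K$.

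Theorem 2 now follows from Propositions 9 and 7. ∎

**Local solvability.** Let $L=\Delta+Y\cdot\nabla+c$ have $L^2_{\rm loc}$ coefficients. On every sufficiently small disc $D_0$ about a given point,
$$Lw=F\ \text{ has a solution }\ w\in W^{2,4/3}(D_0)\cap W_0^{1,4}(D_0)\ \text{ for each }F\in L^{4/3}(D_0).\tag{16}$$
Indeed, by scaling, the Dirichlet inverse of $\Delta$ maps $L^{4/3}\to W_0^{1,4}$ with norm bounded uniformly over radii at most $1$. The $L^2(D_0)$ norms of $Y$ and $c$ tend to zero with the radius, so a Neumann series applies.

**Proof of Theorem 3.** Put $Y=\nabla\gamma/\gamma\in L^2_{\rm loc}$ and $L=\Delta+Y\cdot\nabla$. On $W^{2,4/3}_{\rm loc}$ we have $\operatorname{div}\gamma\nabla=\gamma L$.

Let $u\in H^1_{\rm loc}$ solve $\operatorname{div}\gamma\nabla u=0$, and let $\eta\in C_c^\infty(D_0)$. Then
$$\operatorname{div}\gamma\nabla(\eta u)=\gamma F,\qquad F=2\nabla\eta\cdot\nabla u+u\Delta\eta+uY\cdot\nabla\eta\in L^{4/3}.$$
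By coercivity, $\eta u$ equals the function $w$ in (16). Thus the $H^1_{\rm loc}$ solutions of the conductivity equation are exactly the solutions of $Lu=0$.

The gluing argument above, with $Nu(\varphi)=\int_\Omega\gamma\nabla u\cdot\nabla\varphi$, shows that $L_1$ and $L_2$ match. By Proposition 7, $\gamma_1/\gamma_2$ is constant on $D$. It equals $1$ outside $\Omega$. ∎

## 6. Proof of Theorem 1

Write
$$H=-\Delta-B\cdot\nabla+V,\qquad B=2iA,\qquad V=q+A\cdot A-i\operatorname{div}A .$$
Then $|B|^2,V\in\mathcal M$, because $|\langle\operatorname{div}A,|u|^2\rangle|\le2\|Au\|_2\|\nabla u\|_2$. For distributions $Q$ and vector fields $b$, define
$$\|Q\|_{\mathcal M}=\sup_u\frac{|\langle Q,|u|^2\rangle|}{\|u\|_{H^1}^2},\qquad[b]=\sup_u\frac{\|bu\|_2}{\|u\|_{H^1}}.$$
Then $\mathcal M$ is a Banach space continuously embedded in the tempered distributions, and $\|b\cdot b'\|_{\mathcal M}\le[b][b']$. By polarization, $\langle Q,uw\rangle$ extends continuously to $H^1\times H^1$.

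We use the following theorem of Maz'ya and Verbitsky [MV, Theorems I and II, $n=2$].

> If $Q\in\mathcal M$ is real or complex and $\psi=(1-\Delta)^{-1}Q$, then $\psi\in L^1_{\rm loc}$, $\nabla\psi\in L^2_{\rm loc}$ and $|\nabla\psi|^2\in\mathcal M$.

In particular $\psi\in H^1_{\rm loc}$. The closed graph theorem gives
$$[\nabla(1-\Delta)^{-1}Q]\le C\|Q\|_{\mathcal M}.\tag{17}$$

Dilating the whole problem by a factor $\lambda$ replaces $C_\varepsilon$ by $\lambda^{-2}C_\varepsilon$ in the definition of $\mathcal M$. Theorem 1 is invariant under dilation. We may therefore assume that $[B_j]$ and $\|V_j\|_{\mathcal M}$ are as small as we wish. We choose $K$ and $D$ after this dilation.

**Lemma 10.** *There is $\psi\in H^1$, supported in $K$, such that*
$$c:=\Delta\psi+\nabla\psi\cdot\nabla\psi+B\cdot\nabla\psi-V\tag{18}$$
*belongs to $L^2$, and the following holds. Put $L=\Delta+(B+2\nabla\psi)\cdot\nabla+c$. On any open set, $v\mapsto e^\psi v$ is a bijection from the solutions of $Lv=0$ to the $H^1_{\rm loc}$ solutions of $Hu=0$.*

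*Proof.* We first construct $\psi\in H^1_{\rm loc}$, with $c\in L^2_{\rm loc}$, and cut it off at the end.

**Step 1: the Riccati equation.** Let $J=(1-\Delta)^{-1}$. By (17), the map
$$Q\mapsto\nabla JQ\cdot\nabla JQ+B\cdot\nabla JQ-V$$
is a contraction on a small ball of $\mathcal M$. Let $Q$ be its fixed point and put $\psi=JQ$. We may assume $[\nabla\psi]\le\frac12$. Formula (18) gives $c=\Delta\psi+Q=\psi\in L^2_{\rm loc}$.

**Step 2: $e^\psi\in H^1_{\rm loc}$.** Let $\rho=\min(\operatorname{Re}\psi,t)$ and $\eta\in C_c^\infty$. Then $\eta e^\rho\in H^1$ and
$$\|\eta e^\rho\|_{H^1}\le\|\eta e^\rho\|_2+\|e^\rho\nabla\eta\|_2+\tfrac12\|\eta e^\rho\|_{H^1}.$$
The first two terms on the right are bounded as $t\to\infty$. Hence so is $\|\eta e^\rho\nabla\psi\|_2$, and monotone convergence gives $e^\psi\nabla\psi\in L^2_{\rm loc}$.

**Step 3: conjugation.** Let $v\in W^{2,4/3}_{\rm loc}$. By Step 2, $u=e^\psi v\in H^1_{\rm loc}$. For a test function $\varphi$, use (18) to evaluate $\langle V,u\varphi\rangle$. This is justified by approximating $u$ in $H^1_{\rm loc}$, since $[\nabla\psi]$ and $[B]$ are finite. We obtain
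$$\langle Hu,\varphi\rangle=\int(\nabla u-u\nabla\psi)\cdot(\nabla\varphi-\varphi\nabla\psi-\varphi B)-cu\varphi .$$
Since $\nabla u-u\nabla\psi=e^\psi\nabla v$, integration by parts gives
$$H(e^\psi v)=-e^\psi Lv.\tag{19}$$

Conversely, let $u\in H^1_{\rm loc}$ solve $Hu=0$. Take a small disc $D_0$ and $\eta\in C_c^\infty(D_0)$. Then
$$H(\eta u)=-F,\qquad F=2\nabla\eta\cdot\nabla u+u\Delta\eta+uB\cdot\nabla\eta\in L^2 .$$
Use (16) to solve $Lw=e^{-\psi}F$. By (19), $H$ annihilates $e^\psi w-\eta u\in H^1_0(D_0)$. The form of $H$ is coercive on $H^1_0(D_0)$, because $[B]$ and $\|V\|_{\mathcal M}$ are small. Therefore $\eta e^{-\psi}u=w$. It follows that $v=e^{-\psi}u\in W^{2,4/3}_{\rm loc}$, and $Lv=0$ by (19).

**Step 4: the cutoff.** Outside $\overline\Omega$ we have $H=-\Delta$. There, Step 3 with $u=1$ shows that $e^{-\psi}$ is locally bounded. Also (19) with $v=1$ gives $\Delta e^\psi=ce^\psi\in L^{4/3}_{\rm loc}$. Hence $\nabla\psi=e^{-\psi}\nabla e^\psi\in L^4_{\rm loc}$, and (18) gives $\psi\in H^2_{\rm loc}$ outside $\overline\Omega$.

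Choose $\chi\in C_c^\infty(\operatorname{int}K)$ equal to $1$ near $\overline\Omega$, and replace $\psi$ by $\chi\psi$. The new $c$ lies in $L^2$ and is supported in $K$. The old and new operators $L$ are conjugate by $e^{(1-\chi)\psi}\in H^2_{\rm loc}$, so the bijection persists. ∎

Apply Lemma 10 to $H_1$ and $H_2$. This gives operators $L_j$ with $L^2$ coefficients $Y_j=2iA_j+2\nabla\psi_j$ and $c_j$, all supported in $K$.

By Section 5, the equations $H_ju=0$ match. Since $\psi_j=0$ outside $K$, the equations $L_jv=0$ also match. Proposition 9 provides $\theta$ satisfying (15). The first identity in (15) says
$$A_2-A_1=-i\nabla(\theta+\psi_1-\psi_2).$$
From (18) and the definition of $V$,
$$q_j=\tfrac12\operatorname{div}Y_j+\tfrac14Y_j\cdot Y_j-c_j .$$
The right side is unchanged by the transformation (15). Hence $q_1=q_2$. ∎
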